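\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

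\title[A sublinear Kreiss matrix theorem]{Functional calculus for Kreiss bounded operators and a sublinear Kreiss matrix theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $N\times N$ matrix $T$ with Kreiss constant $K$ satisfies $\|T^{n}\|\leq 60K\min(n,N)^{1-(64K)^{-2}}$ for all $n\geq1$. For fixed $K$, the dependence on the dimension in the Kreiss matrix theorem is therefore sublinear. The order $K^{-2}$ of the gain in the exponent is optimal. The bound comes from a functional calculus estimate on uniformly convex spaces, and sublinear growth turns out to characterize superreflexivity. We also show that every Kreiss bounded operator on a superreflexive space is uniformly Kreiss bounded and mean ergodic. For unbounded operators we obtain an $\HT^{\infty}$-calculus with a loss of less than one derivative, and stability estimates for rational approximation schemes.
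\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $T$ be a bounded operator on a complex Banach space $X$, with spectrum in the closed unit disc. One calls $T$ \emph{Kreiss bounded} with constant $K\geq1$ if
\begin{equation}\label{eq:Kreiss}
\|(z-T)^{-1}\|\leq\frac{K}{|z|-1}\qquad(|z|>1).
\end{equation}
The matrix theorem of Kreiss \cite{Kreiss} says that, if $X$ has finite dimension $N$, then \eqref{eq:Kreiss} yields a bound for the powers of $T$ which depends only on $K$ and $N$. It is a basic tool in the stability theory of difference schemes. In its final form, due to LeVeque and Trefethen \cite{LeVeque-Trefethen} and Spijker \cite{Spijker}, it reads
\begin{equation}\label{eq:classical}
\|T^{n}\|\leq eK\min(n+1,N)\qquad(n\in\N).
\end{equation}

The factor $eN$ is asymptotically optimal, but in the examples from \cite{LeVeque-Trefethen} which show this $K$ tends to infinity. When a discretization is refined, one is interested in fixed $K$ and growing $N$. For the Euclidean norm, Spijker, Tracogna and Welfert \cite{STW} showed that for each $\eps>0$ there is a $K$ for which growth of order $N^{1-\eps}$ occurs. This leaves the question whether the growth is sublinear in $N$ for every fixed $K$. Nikolski \cite{Nikolski} studied this question and obtained sublinear bounds for matrices with unimodular spectrum, by way of the basis properties of their eigenvectors. To our knowledge the general case has remained open. We settle it here.

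\begin{theorem}\label{thm:matrix}
Let $T$ be an $N\times N$ matrix which satisfies \eqref{eq:Kreiss} in the Euclidean operator norm. Then
\[
\|T^{n}\|\leq 60K\min(n,N)^{1-(64K)^{-2}}\qquad(n\in\N).
\]
\end{theorem}

Proposition \ref{prop:sharp} provides, for each $K>9$, matrices with growth of order $N^{1-81K^{-2}}$. So the exponent is optimal up to the numerical factor in front of $K^{-2}$.

Theorem \ref{thm:matrix} is a special case of a functional calculus estimate. Let $\delta_{X}$ be the modulus of convexity of $X$ (see \eqref{eq:modulus}), and set
\begin{equation}\label{eq:theta}
\theta:=1-\tfrac{1}{32}\,\delta_{X}\big(\tfrac{1}{4K}\big).
\end{equation}
Then $\theta<1$ whenever $X$ is uniformly convex. The next statement is contained in Theorem \ref{thm:rational} and Corollary \ref{cor:algebraic}.

\begin{theorem}\label{thm:main}
Let $T$ be Kreiss bounded with constant $K$ on a uniformly convex Banach space $X$. Then
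\begin{equation}\label{eq:main}
\|r(T)\|\leq 60Kn^{\theta}\sup_{|z|\leq1}|r(z)|
\end{equation}
for each $n\in\N$ and each rational function $r$ of degree at most $n$ without poles in the closed unit disc. If $\dim X=N<\infty$, then $n$ may be replaced by $\min(n,N)$.
\end{theorem}

With $\theta=1$ and another constant, \eqref{eq:main} holds on all Banach spaces; see the work of Vitse \cite{Vitse}. After renorming, Theorem \ref{thm:main} applies to every superreflexive space. This is as far as one can go: by Proposition \ref{prop:converse}, on the finite-dimensional subspaces of any other Banach space linear growth occurs for a fixed $K$.

The growth of $\|T^{n}\|$ in terms of $n$ alone has a separate history. It can be linear on a general Banach space \cite{Shields}. On Hilbert spaces it is $O(n/\sqrt{\log n})$ by \cite{Bonilla-Muller,CCEL}, and logarithmic gains on $L^{p}$-spaces and UMD spaces are due to Cuny \cite{Cuny}. We understand that Arnold has recently obtained a power gain in $n$ on Hilbert spaces, and possibly on further spaces. We could not consult that work, and we claim no priority for bounds on $\|T^{n}\|$ in terms of $n$ alone. Such bounds do not control $\sup_{n}\|T^{n}\|$ in terms of $N$. For this we need \eqref{eq:main} for rational functions whose poles lie at many different distances from the unit circle.

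Our method answers a second question. Recall that $T$ is \emph{uniformly Kreiss bounded} if the partial sums of the Neumann series for $(z-T)^{-1}$ satisfy an estimate as in \eqref{eq:Kreiss} with a common constant. By \cite{MSZ} this is equivalent to
\begin{equation}\label{eq:uniform}
\sup_{n\in\N}\,\sup_{|\lambda|=1}\Big\|\frac{1}{n}\sum_{k=0}^{n-1}\lambda^{k}T^{k}\Big\|<\infty.
\end{equation}
On general Banach spaces \eqref{eq:uniform} is strictly stronger than \eqref{eq:Kreiss}, see \cite{Strikwerda-Wade}. On reflexive spaces \eqref{eq:Kreiss} implies strong convergence of the Ces\`aro means of each order $\alpha>1$, see \cite{CCEL}. As far as we know, it was open even for Hilbert spaces whether \eqref{eq:Kreiss} implies \eqref{eq:uniform}, and whether one may take $\alpha=1$.

\begin{theorem}\label{thm:ergodic}
Every Kreiss bounded operator on a superreflexive Banach space is uniformly Kreiss bounded and mean ergodic.
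\end{theorem}

A related result is a theorem of Rozendaal \cite{Rozendaal}. He showed that if $-iA$ generates a $C_{0}$-group on a space with type $p$ and cotype $q$, then the supremum norm of $f$ on a strip controls $f(A)$ up to a loss of $\frac1p-\frac1q$ derivatives, and he deduced stability results for rational approximation. Our estimates also keep the supremum norm of $f$, and let the geometry of $X$ reduce the loss to a fractional power. Theorem \ref{thm:Hinfty} is modeled on his theorem, and is its counterpart under a Kreiss condition.

Our setting differs from his in two respects. Rademacher type and cotype do not suffice here (Remark \ref{rem:type}), and we use uniform convexity, or equivalently finite martingale cotype. Also, there is no group to which a transference principle could be applied. We instead write $f(A)$ as a Cauchy--Green integral, following Dyn'kin \cite{Dynkin}, and we cut this integral up with Vitushkin's localization operator. A single resolvent distinguishes two of the pieces, and uniform convexity then improves on the triangle inequality. Iterating such a gain is the device of Gurari\u{\i} and Gurari\u{\i} \cite{Gurarii} and James \cite{James72} for Schauder bases; see also McCarthy and Schwartz \cite{McCarthy-Schwartz}. It was applied to operators with spectral projections in \cite{Berkson,Nikolski}. What is new here is that no projections are needed. The cost of repeated localization grows only additively, whereas the gains multiply.

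Section \ref{sec:preliminaries} collects the tools, and Section \ref{sec:localization} contains the central estimate. Theorems \ref{thm:matrix}, \ref{thm:main} and \ref{thm:ergodic} are proved in Section \ref{sec:Kreiss}. Section \ref{sec:unbounded} deals with unbounded operators and rational approximation, and Section \ref{sec:sharpness} with sharpness.

\subsection{Notation and terminology}

Banach spaces are complex and nonzero, and $\N=\{1,2,\ldots\}$. The open disc with center $a$ and radius $\rho$ is $B(a,\rho)$. We put $\Disc:=B(0,1)$, $\T:=\partial\Disc$ and $\C_{+}:=\{z\mid\Real z>0\}$. Area measure is denoted by $m$, and $\db:=\frac12(\partial_{x}+i\partial_{y})$. For a function on $\C$, the supremum norm over all of $\C$ is $\|\cdot\|_{\infty}$. The spaces $L^{p}(\T)$ and convolution on $\T$ refer to normalized arc length. The degree of a rational function is its number of poles on the Riemann sphere, counted with multiplicity.

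For a closed operator $A$ on $X$ with domain $D(A)$ and spectrum $\sigma(A)$ we let $R(z,A):=(z-A)^{-1}$, and $D_{A}(\theta,1)$ is the real interpolation space $(X,D(A))_{\theta,1}$. The letter $\theta$ always stands for the number in \eqref{eq:theta}.

\section{Functional calculus and Banach space geometry}\label{sec:preliminaries}

The material in this section is classical.

\subsection{The Cauchy transform}

For a bounded measurable $g:\C\to\C$ with compact support, let
\[
\Ca g(w):=\frac1\pi\int_{\C}\frac{g(z)}{w-z}\,\ud m(z)\qquad(w\in\C).
\]
Then $\Ca g$ is continuous, vanishes at infinity and satisfies $\db\Ca g=g$ as a distribution. Let $\A$ consist of the bounded continuous $f:\C\to\C$ for which the distribution $\db f$ is a bounded function with compact support. By Weyl's lemma and Liouville's theorem, each $f\in\A$ is holomorphic near infinity and
\begin{equation}\label{eq:Green}
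f=f(\infty)+\Ca(\db f).
\end{equation}
Mollification shows that $\A$ is an algebra on which $\db$ obeys the Leibniz rule. It contains all bounded Lipschitz functions which are holomorphic outside a compact set.

We measure the cost of a cutoff $\Phi\in\A$ by the seminorm
\[
[\Phi]:=\sup_{w\in\C}\frac1\pi\int_{\C}\frac{|\db\Phi(z)|}{|w-z|}\,\ud m(z).
\]
The Leibniz rule gives
\begin{equation}\label{eq:additive}
[\Phi\Psi]\leq[\Phi]+[\Psi]\qquad\text{if }\|\Phi\|_{\infty}\leq1\text{ and }\|\Psi\|_{\infty}\leq1.
\end{equation}
For $a\in\C$ and $\rho>0$ set
\[
\chi_{a,\rho}(z):=\min\big(1,\max(2-|z-a|/\rho,0)\big).
\]
This function equals $1$ on $B(a,\rho)$ and $0$ outside $B(a,2\rho)$, and $|\db\chi_{a,\rho}|=\frac{1}{2\rho}$ in between. The integral of $|w-z|^{-1}$ over a disc of radius $2\rho$ is at most $4\pi\rho$, so
\begin{equation}\label{eq:bump}
[\chi_{a,\rho}]\leq2.
\end{equation}
The following is Vitushkin's localization estimate (see \cite[Chapters II and VIII]{Gamelin}).

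\begin{lemma}\label{lem:Vitushkin}
Let $f,\Phi\in\A$ with $f(\infty)=0$. Then $\|\Ca(\Phi\,\db f)\|_{\infty}\leq(\|\Phi\|_{\infty}+[\Phi])\|f\|_{\infty}$.
\end{lemma}
\begin{proof}
By \eqref{eq:Green} for the function $\Phi f$, one has $\Ca(\Phi\,\db f)=\Phi f-\Ca(f\,\db\Phi)$.
\end{proof}

\subsection{Functional calculus}

\begin{definition}
Let $W\subsetneq\C$ be nonempty, closed and convex, and let $K\geq1$. A closed operator $A$ on $X$ is \emph{Kreiss bounded for $W$} with constant $K$ if $\sigma(A)\subseteq W$ and
\[
\|R(z,A)\|\leq\frac{K}{\dist(z,W)}\qquad(z\in\C\setminus W).
\]
\end{definition}

Let $\A_{0}(W)$ be the set of $f\in\A$ with $f(\infty)=0$ and $\supp(\db f)\cap W=\emptyset$. Such an $f$ is holomorphic near $W\cup\{\infty\}$. So $f(A)\in\La(X)$ is defined by the Riesz--Dunford calculus \cite[Sections VII.3 and VII.9]{Dunford-Schwartz}, and for bounded $A$ it depends only on the values of $f$ near $\sigma(A)$. Inserting \eqref{eq:Green} into the Cauchy integral for $f(A)$ and using Fubini's theorem, one finds
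\begin{equation}\label{eq:calculus}
f(A)=-\frac1\pi\int_{\C}\db f(z)R(z,A)\,\ud m(z).
\end{equation}
In particular,
\begin{equation}\label{eq:trivial}
\|f(A)\|\leq K\Lambda(f),\qquad\text{where}\quad\Lambda(f):=\frac1\pi\int_{\C\setminus W}\frac{|\db f(z)|}{\dist(z,W)}\,\ud m(z).
\end{equation}

To pass from the degree of a function to the dimension of the space we use Schur's algorithm. For the use of interpolation to this end, compare \cite{Vitse}.

\begin{lemma}\label{lem:Schur}
Let $\Omega$ be $\Disc$ or $\C_{+}$. Let $f$ be holomorphic on $\Omega$ with $|f|\leq1$, and let $q$ be a polynomial of degree $N\geq0$ with all its zeros in $\Omega$. Then there is a rational function $r$ of degree at most $N$ such that $|r|\leq1$ on $\overline{\Omega}$ and $(f-r)/q$ is holomorphic on $\Omega$.
\end{lemma}
\begin{proof}
A M\"obius transformation reduces matters to $\Omega=\Disc$. We argue by induction, taking $r=0$ if $N=0$. Let $q(\lambda)=0$ and $c:=f(\lambda)$. If $|c|=1$ then $f$ is constant and we take $r=f$. Otherwise write $b_{a}(z):=(z-a)/(1-\overline{a}z)$. The function $f_{1}:=(b_{c}\circ f)/b_{\lambda}$ is holomorphic and bounded by $1$, by the Schwarz lemma. Let $r_{1}$ be the rational function associated with $f_{1}$ and $q(z)/(z-\lambda)$, and put $r:=b_{-c}\circ(b_{\lambda}r_{1})$. Then $f-r$ is the product of $b_{\lambda}(f_{1}-r_{1})$ and a holomorphic function on $\Disc$.
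\end{proof}

\subsection{Uniform convexity}

The \emph{modulus of convexity} of $X$ is
\begin{equation}\label{eq:modulus}
\delta_{X}(t):=\inf\big\{1-\tfrac12\|x+y\|\,\big|\,\|x\|\leq1,\ \|y\|\leq1,\ \|x-y\|\geq t\big\}
\end{equation}
for $t\in(0,2]$, and $X$ is \emph{uniformly convex} if $\delta_{X}(t)>0$ for all such $t$. The choice $y=(1-t)x$ shows that $\delta_{X}(t)\leq t/2$. On a Hilbert space the parallelogram law gives $\delta_{X}(t)\geq t^{2}/8$.

A space $X$ is \emph{superreflexive} if each Banach space which is finitely representable in $X$ is reflexive. By \cite{Enflo}, this holds if and only if $X$ has an equivalent uniformly convex norm. By \cite{Pisier} it is also equivalent to martingale cotype $q$ for some $q<\infty$, and one can then arrange that $\delta_{X}(t)\geq ct^{q}$ for some $c>0$. For such a norm, $1-\theta$ is at least a constant multiple of $K^{-q}$.

\section{A localization principle}\label{sec:localization}

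We now improve \eqref{eq:trivial} by a power. The first step is to find two portions of a measure which are far apart, relative to the diameter of one of them. Throughout this section $\eta:=10^{-6}$.

\begin{lemma}\label{lem:split}
Let $E\subseteq\C$ be compact, and let $\mu$ be a positive measure on $E$ with a bounded density with respect to $m$ and with total mass $t>0$. Then there exist $a\in E$, $\rho>0$ and Lipschitz functions $\ph_{1},\ph_{2}\in\A$ with values in $[0,1]$ such that
\begin{itemize}
\item $\ph_{1}=0$ outside $B(a,2\rho)$, and $\ph_{2}=0$ on $B(a,162\rho)$;
\item $[\ph_{j}]\leq2$ and $\int\ph_{j}\,\ud\mu=\eta t$ for $j=1,2$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $\rho\mapsto\max_{a\in E}\mu(B(a,\rho))$ is continuous, tends to $0$ as $\rho\to0$ and equals $t$ for large $\rho$. Choose $\rho$ such that its value is $\eta t$, and let the maximum be attained at $a\in E$. Consider a maximal subset of $E\cap B(a,324\rho)$ whose points have mutual distances at least $\rho$. A comparison of areas shows that it has at most $649^{2}$ elements, and the discs of radius $\rho$ around these points cover $E\cap B(a,324\rho)$. Therefore
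\[
\mu(B(a,324\rho))\leq649^{2}\eta t\leq t/2.
\]
So both $\chi_{a,\rho}$ and $1-\chi_{a,162\rho}$ have integral at least $\eta t$. Multiply them by suitable constants in $(0,1]$ to obtain $\ph_{1}$ and $\ph_{2}$, and use \eqref{eq:bump}.
\end{proof}

\begin{theorem}\label{thm:localization}
Let $W\subsetneq\C$ be nonempty, closed and convex. Let $A$ be Kreiss bounded for $W$ with constant $K$ on a uniformly convex space $X$. Then
\[
\|f(A)\|\leq2K\,\|f\|_{\infty}^{1-\theta}\Lambda(f)^{\theta}\qquad(f\in\A_{0}(W)).
\]
\end{theorem}
\begin{proof}
By homogeneity and \eqref{eq:trivial} we may suppose that $\|f\|_{\infty}=1$ and $\Lambda:=\Lambda(f)\geq1$. Fix $x\in X$ with $\|x\|\leq1$, and let $E:=\supp(\db f)$. For $\Phi\in\A$ set
\[
u(\Phi):=\frac{1}{\pi K}\int_{E}\Phi(z)\,\db f(z)R(z,A)x\,\ud m(z),\qquad
\tau(\Phi):=\frac1\pi\int_{E}\frac{|\Phi(z)\,\db f(z)|}{\dist(z,W)}\,\ud m(z).
\]
Then $f(A)x=-Ku(1)$, $\tau(1)=\Lambda$ and $\|u(\Phi)\|\leq\tau(\Phi)$. Define
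\[
\delta:=\delta_{X}\big(\tfrac{1}{4K}\big)\leq\tfrac18,\qquad\eps:=\frac{\delta}{16},\qquad d:=1+\frac{2}{\eta}\log\Lambda,\qquad t_{0}:=\frac{8d}{\eta}.
\]
Call $\Phi\in\A$ \emph{admissible} if $\|\Phi\|_{\infty}\leq1$ and $\tau(\Phi)\leq\Lambda e^{-\eta[\Phi]/2}$. We claim that
\begin{equation}\label{eq:claim}
\|u(\Phi)\|\leq t_{0}^{\eps}\,\tau(\Phi)^{1-\eps}\qquad\text{for all admissible }\Phi.
\end{equation}
This suffices. Indeed, $d\leq4\eta^{-1}\Lambda^{1/2}$, so $t_{0}\leq32\eta^{-2}\Lambda^{1/2}\leq2^{45}\Lambda^{1/2}$. The constant function $1$ is admissible and $\eps\leq\frac1{128}$, so \eqref{eq:claim} gives $\|u(1)\|\leq2\Lambda^{1-\eps/2}=2\Lambda^{\theta}$.

If $\tau(\Phi)\leq t_{0}$, then \eqref{eq:claim} follows from $\|u(\Phi)\|\leq\tau(\Phi)$. We proceed by induction on the least integer $k\geq0$ with $(1-2\eta)^{k}\tau(\Phi)\leq t_{0}$. So let $\Phi$ be admissible with $t:=\tau(\Phi)>t_{0}$, and assume \eqref{eq:claim} for all admissible $\Psi$ with $\tau(\Psi)\leq(1-2\eta)t$.

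\emph{Step 1: decomposition.} Apply Lemma \ref{lem:split} to the measure on $E$ with density $|\Phi\,\db f|/(\pi\dist(\cdot,W))$, which has mass $t$. With $a,\rho,\ph_{1},\ph_{2}$ from that lemma, put $\ph_{0}:=1-\ph_{1}-\ph_{2}$. Then $0\leq\ph_{0}\leq1$ and $[\ph_{0}]\leq4$.

Since $W$ is convex and $a\notin W$, moving from $a$ directly away from the nearest point of $W$ leads to a point $b$ with $|b-a|=18\rho$ and $\dist(b,W)\geq18\rho$. Set
\[
S:=(b-a)R(b,A),\qquad h(z):=\frac{b-a}{b-z}.
\]
Then $\|S\|\leq K$. On $\supp(\ph_{1})$ one has $|h(z)-1|=\frac{|z-a|}{|b-z|}\leq\frac{2}{16}$, and on $\supp(\ph_{2})$ one has $|h(z)|\leq\frac{18}{144}$. Both $\ph_{1}$ and $\ph_{2}$ vanish near the pole $b$ of $h$. Hence
\[
\psi_{1}:=8(h-1)\ph_{1},\qquad\psi_{2}:=8h\ph_{2}
\]
belong to $\A$, with $|\psi_{j}|\leq\ph_{j}$ and $|\db\psi_{j}|\leq|\db\ph_{j}|$. In particular $[\psi_{j}]\leq2$. Moreover,
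\[
\tau(\ph_{0}\Phi)=(1-2\eta)t,\qquad\tau(\psi_{j}\Phi)\leq\tau(\ph_{j}\Phi)=\eta t\qquad(j=1,2).
\]
If $\Psi$ is any of these five products, then $[\Psi]\leq[\Phi]+4$ by \eqref{eq:additive}, and
\[
\tau(\Psi)\leq(1-2\eta)t\leq e^{-2\eta}\Lambda e^{-\eta[\Phi]/2}\leq\Lambda e^{-\eta[\Psi]/2}.
\]
So $\Psi$ is admissible, and the induction hypothesis applies to it. Write $u_{j}:=u(\ph_{j}\Phi)$ for $j=0,1,2$, and $M:=t_{0}^{\eps}(\eta t)^{1-\eps}$. We have shown that
\begin{equation}\label{eq:pieces}
\|u_{0}\|\leq t_{0}^{\eps}((1-2\eta)t)^{1-\eps},\qquad\|u_{j}\|\leq M,\qquad\|u(\psi_{j}\Phi)\|\leq M\qquad(j=1,2).
\end{equation}
Note also that $M\geq\eta t_{0}=8d$.

\emph{Step 2: separation.} The resolvent identity gives
\[
SR(z,A)x=h(z)R(z,A)x-\frac{1}{b-z}Sx\qquad(z\in E\setminus\{b\}).
\]
Multiply by $(\pi K)^{-1}\ph_{j}\Phi\,\db f$ and integrate. With $\gamma_{j}:=\Ca(\ph_{j}\Phi\,\db f)(b)$, the result is
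\[
Su_{1}=u_{1}+\tfrac18u(\psi_{1}\Phi)-\gamma_{1}K^{-1}Sx,\qquad Su_{2}=\tfrac18u(\psi_{2}\Phi)-\gamma_{2}K^{-1}Sx.
\]
For $j=1,2$ the function $\ph_{j}\Phi$ is admissible and $\tau(\ph_{j}\Phi)=\eta t\geq1$, which forces $[\ph_{j}\Phi]\leq\frac2\eta\log\Lambda$. Lemma \ref{lem:Vitushkin} now yields $|\gamma_{j}|\leq d\leq M/8$. Combined with \eqref{eq:pieces}, this shows that $\|S(u_{1}-u_{2})-u_{1}\|\leq M/2$. Therefore
\begin{equation}\label{eq:separation}
K\|u_{1}-u_{2}\|\geq\|u_{1}\|-\tfrac12M.
\end{equation}

\emph{Step 3: the gain.} We have
\begin{equation}\label{eq:gain}
\|u_{1}+u_{2}\|\leq2(1-\delta)M.
\end{equation}
If $\|u_{1}\|\leq\frac34M$, this follows from the triangle inequality because $\delta\leq\frac18$. If not, then $\|u_{1}-u_{2}\|\geq M/(4K)$ by \eqref{eq:separation}, and we apply \eqref{eq:modulus} to $u_{1}/M$ and $u_{2}/M$. Since $u(\Phi)=u_{0}+u_{1}+u_{2}$, it follows from \eqref{eq:pieces} and \eqref{eq:gain} that
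\[
\|u(\Phi)\|\leq t_{0}^{\eps}\,t^{1-\eps}\big((1-2\eta)^{1-\eps}+2\eta(1-\delta)\eta^{-\eps}\big).
\]
By concavity, $(1-2\eta)^{1-\eps}\leq1-2\eta(1-\eps)$. As $\log(1/\eta)\leq14$, we also have
\[
(1-\delta)\eta^{-\eps}\leq e^{-16\eps+14\eps}\leq1-\eps.
\]
So the expression in parentheses is at most $1$, and \eqref{eq:claim} follows.
\end{proof}

\section{Results for Kreiss bounded operators}\label{sec:Kreiss}

To apply Theorem \ref{thm:localization} to a function given near $W$, we need an extension to the plane for which both $\|f\|_{\infty}$ and $\Lambda(f)$ are under control.

\subsection{The main result for Kreiss bounded operators}

We treat the disc and the half-plane together.

\begin{theorem}\label{thm:rational}
Let $W$ be $\overline{\Disc}$ or $\overline{\C_{+}}$. Let $A$ be Kreiss bounded for $W$ with constant $K$ on a uniformly convex space $X$, with $A\in\La(X)$ if $W=\overline{\Disc}$. Then
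\[
\|r(A)\|\leq60Kn^{\theta}
\]
for all $n\in\N$ and all rational functions $r$ of degree at most $n$ with $|r|\leq1$ on $W$.
\end{theorem}
\begin{proof}
We may suppose that $r$ is not constant. Let $\kappa(w):=w\chi_{0,2}(w)$, with $\kappa(\infty):=0$. Then $|\kappa|\leq2$ and $|\db\kappa(w)|\leq\ind_{\{2<|w|<4\}}$ almost everywhere. The functions
\[
F:=\kappa\circ r,\qquad v:=\min\big(1,\max(|r|-1,0)\big)
\]
are Lipschitz. One has $F=r$ on the open set $\{|r|<2\}\supseteq W$, while $v=0$ on $W$ and $v=1$ on $\{|r|\geq2\}$. Almost everywhere,
\[
|\db F|\leq v\,|r'|\ind_{\{2<|r|<4\}},\qquad|\nabla v|=|r'|\ind_{\{1<|r|<2\}}.
\]
Since $r$ takes each value at most $n$ times, the area formula gives
\begin{equation}\label{eq:area}
\int_{\{2<|r|<4\}}|r'|^{2}\,\ud m\leq12\pi n,\qquad\int_{\C}|\nabla v|^{2}\,\ud m\leq3\pi n.
\end{equation}
We combine this with Hardy's inequality $\int_{0}^{\ell}|g(s)/s|^{2}\,\ud s\leq4\int_{0}^{\ell}|g'(s)|^{2}\,\ud s$, valid for $\ell\in(0,\infty]$ and Lipschitz functions $g$ with $g(0)=0$.

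First let $W=\overline{\C_{+}}$. Then $|r(\infty)|\leq1$, so $f:=F-r(\infty)$ lies in $\A_{0}(W)$. It satisfies $\|f\|_{\infty}\leq3$ and $r(A)=r(\infty)+f(A)$. Hardy's inequality on horizontal half-lines yields
\[
\int_{\C\setminus W}\frac{v(z)^{2}}{\dist(z,W)^{2}}\,\ud m(z)\leq12\pi n.
\]
By \eqref{eq:area} and the Cauchy--Schwarz inequality, $\Lambda(f)\leq12n$. So Theorem \ref{thm:localization} gives $\|r(A)\|\leq1+24Kn^{\theta}$.

Next let $W=\overline{\Disc}$. Now $f:=\chi_{0,2}F$ lies in $\A_{0}(W)$, with $\|f\|_{\infty}\leq2$ and $r(A)=f(A)$. On the annulus $\{1<|z|<4\}$ the Jacobian of polar coordinates lies between $1$ and $4$. Hence Hardy's inequality on radial segments yields
\[
\int_{\{1<|z|<4\}}\frac{v(z)^{2}}{(|z|-1)^{2}}\,\ud m(z)\leq16\int_{\C}|\nabla v|^{2}\,\ud m\leq48\pi n.
\]
Thus the term $\chi_{0,2}\,\db F$ contributes at most $24n$ to $\Lambda(f)$. The term $F\,\db\chi_{0,2}$ is bounded by $\frac12$ and supported in $\{2\leq|z|\leq4\}$, so it contributes at most $6$. Therefore $\Lambda(f)\leq30n$, and Theorem \ref{thm:localization} completes the proof.
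\end{proof}

\begin{corollary}\label{cor:algebraic}
In the setting of Theorem \ref{thm:rational}, suppose that $\dim X=N<\infty$. Then $\|f(A)\|\leq60KN^{\theta}$ for each function $f$ which is holomorphic near $W$ and satisfies $|f|\leq1$ on $W$.
\end{corollary}
\begin{proof}
Let $c$ be an interior point of $W$, and let $s\in(0,1)$. The operator $A_{s}:=(1-s)A+sc$ is Kreiss bounded with constant $K$ for $(1-s)W+sc$. This set lies in the interior of $W$, so $A_{s}$ is also Kreiss bounded for $W$ with constant $K$. Apply Lemma \ref{lem:Schur} to $f$ and the characteristic polynomial of $A_{s}$. The resulting rational function $r$ satisfies $f(A_{s})=r(A_{s})$, by the Cayley--Hamilton theorem. Now use Theorem \ref{thm:rational} and let $s\to0$.
\end{proof}

This proves Theorem \ref{thm:main}. On a Hilbert space $\delta_{X}(\frac1{4K})\geq\frac{1}{128K^{2}}$, so that $\theta\leq1-(64K)^{-2}$. Theorem \ref{thm:matrix} follows by taking $r(z)=z^{n}$.

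\begin{remark}
For $p\in(1,2]$ one has $\delta_{L^{p}}(t)\geq(p-1)t^{2}/8$, see \cite{BCL}. An operator and its adjoint have the same Kreiss constant. So for each $p\in(1,\infty)$, Theorem \ref{thm:matrix} holds in the $\ell^{p}$ operator norm with the exponent $1-\min(p-1,\frac{1}{p-1})(64K)^{-2}$.
\end{remark}

\subsection{Ces\`aro means}

For polynomials the supremum norm can be replaced by an integral norm. It is essential for Theorem \ref{thm:ergodic} that some $p>1$ is allowed.

\begin{proposition}\label{prop:Lp}
Let $T\in\La(X)$ satisfy \eqref{eq:Kreiss} on a uniformly convex space $X$, and let $p\in[1,1/\theta)$. Then there is a $C\geq0$, depending only on $K$, $\theta$ and $p$, such that
\[
\|f(T)\|\leq Cn^{1/p}\|f\|_{L^{p}(\T)}
\]
for all $n\in\N$ and all polynomials $f$ of degree at most $n$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:restricted}
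\|f(T)\|\leq6e^{2}K\,\|f\|_{L^{\infty}(\T)}^{1-\theta}\big(n\|f\|_{L^{1}(\T)}\big)^{\theta}.
\end{equation}
The integral means of the polynomial $z^{n}f(1/z)$ increase with the radius. Hence $\|f(\rho\,\cdot)\|_{L^{s}(\T)}\leq\rho^{n}\|f\|_{L^{s}(\T)}\leq e^{2}\|f\|_{L^{s}(\T)}$ for $1\leq\rho\leq1+\frac2n$ and $s\in\{1,\infty\}$. Let $\psi$ be the continuous radial function which equals $1$ for $|z|\leq1+\frac1n$, equals $0$ for $|z|\geq1+\frac2n$ and is affine in $|z|$ in between. Then $\psi f\in\A_{0}(\overline{\Disc})$ and $\|\psi f\|_{\infty}\leq e^{2}\|f\|_{L^{\infty}(\T)}$. Moreover,
\[
\Lambda(\psi f)\leq\frac{n^{2}}{2\pi}\int_{1+1/n}^{1+2/n}2\pi\rho\,\|f(\rho\,\cdot)\|_{L^{1}(\T)}\,\ud\rho\leq3e^{2}n\|f\|_{L^{1}(\T)}.
\]
So \eqref{eq:restricted} follows from Theorem \ref{thm:localization}.

Next we use a dyadic decomposition. Let $V_{0}(z):=1+z$. For $j\geq1$, let $V_{j}$ be the polynomial whose sequence of coefficients equals $1$ at $2^{j}$, vanishes outside $(2^{j-1},2^{j+1})$ and is affine on $[2^{j-1},2^{j}]$ and on $[2^{j},2^{j+1}]$. Such a $V_{j}$ is a combination of two modulated Fej\'er kernels with weights $1$ and $\frac12$. For all $j\geq0$ one thus has $\|V_{j}\|_{L^{1}(\T)}\leq\frac32$ and $\|V_{j}\|_{L^{\infty}(\T)}\leq2^{j+1}$. Also, $f=\sum_{2^{j}<2n}V_{j}\ast f$. It therefore suffices to prove
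\begin{equation}\label{eq:dyadic}
\|(V_{j}\ast f)(T)\|\leq C'2^{j/p}\|f\|_{L^{p}(\T)}\qquad(j\geq0).
\end{equation}

Fix $j$, and normalize $f$ so that $2^{j}\|f\|_{L^{p}(\T)}^{p}=1$. On $\T$, set $f_{0}:=f\ind_{\{|f|>1\}}$ and $f_{k}:=f\ind_{\{2^{-k}<|f|\leq2^{1-k}\}}$ for $k\geq1$. Then $2^{j}\|f_{k}\|_{L^{1}(\T)}\leq2^{k(p-1)}$ for all $k\geq0$. It follows that
\[
\|V_{j}\ast f_{k}\|_{L^{\infty}(\T)}\leq3\cdot2^{-k},\qquad2^{j+1}\|V_{j}\ast f_{k}\|_{L^{1}(\T)}\leq3\cdot2^{k(p-1)},
\]
where for $k=0$ the first estimate uses the bound for $\|V_{j}\|_{L^{\infty}(\T)}$. The polynomial $V_{j}\ast f_{k}$ has degree at most $2^{j+1}$, so \eqref{eq:restricted} gives
\[
\|(V_{j}\ast f_{k})(T)\|\leq18e^{2}K\,2^{-k(1-p\theta)}.
\]
Since $p\theta<1$, summation over $k$ yields \eqref{eq:dyadic}.
\end{proof}

Applying Proposition \ref{prop:Lp} to each $V_{j}\ast f$ shows that $\|f(T)\|$ is at most a constant multiple of $\sum_{j}2^{j/p}\|V_{j}\ast f\|_{L^{p}(\T)}$. In other words, $T$ has a bounded calculus for the analytic Besov space $B^{1/p}_{p,1}$ for some $p>1$. The case $p=1$ holds on every Banach space \cite{Vitse}.

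\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
The hypothesis and the conclusions are invariant under renorming, so we may suppose that $X$ is uniformly convex. Fix $p\in(1,1/\theta)$ and let $g_{n}(z):=\frac1n\sum_{k=0}^{n-1}z^{k}$. Since $|g_{n}(e^{is})|\leq\min(1,\frac{\pi}{n|s|})$ for $|s|\leq\pi$,
\[
n\|g_{n}\|_{L^{p}(\T)}^{p}\leq\frac{n}{\pi}\int_{0}^{\infty}\min\Big(1,\frac{\pi}{ns}\Big)^{p}\,\ud s=\frac{p}{p-1}.
\]
Proposition \ref{prop:Lp}, applied to $g_{n}(\lambda\,\cdot)$ for $|\lambda|=1$, now gives \eqref{eq:uniform}. Moreover, $\|T^{n}\|/n\to0$ by Theorem \ref{thm:main}. On a reflexive space, an operator with bounded Ces\`aro means and with $T^{n}/n\to0$ is mean ergodic \cite[Section VIII.5]{Dunford-Schwartz}.
\end{proof}

\section{Results for unbounded operators}\label{sec:unbounded}

In this section $X$ is uniformly convex and $A$ is Kreiss bounded for $\overline{\C_{+}}$ with constant $K$. That is,
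\begin{equation}\label{eq:half-plane}
\|(\lambda+A)^{-1}\|\leq\frac{K}{\Real\lambda}\qquad(\lambda\in\C_{+}).
\end{equation}
We do not assume that $-A$ generates a $C_{0}$-semigroup.

\subsection{$\HT^{\infty}$-calculus with a fractional loss}

Fix $\w>0$ and set $\Pi_{\w}:=\{z\mid\Real z>-\w\}$. Let $\HT^{\infty}(\Pi_{\w})$ be the algebra of bounded holomorphic functions on $\Pi_{\w}$. We recall the half-plane calculus from \cite{BHM}. If $g\in\HT^{\infty}(\Pi_{\w})$ is $O(|z|^{-2})$ at infinity, then
\begin{equation}\label{eq:line}
g(A):=-\frac{1}{2\pi}\int_{\R}g(\xi+iy)R(\xi+iy,A)\,\ud y
\end{equation}
for any $\xi\in(-\w,0)$. For general $f\in\HT^{\infty}(\Pi_{\w})$ one obtains a closed operator $f(A)$ by regularization, and $f(A)g(A)=(fg)(A)$ for $g$ as above.

\begin{theorem}\label{thm:Hinfty}
There is a $C\geq0$, depending only on $K$, $\theta$ and $\w$, such that for all $f\in\HT^{\infty}(\Pi_{\w})$ and $x\in D_{A}(\theta,1)$ one has $x\in D(f(A))$ and
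\[
\|f(A)x\|\leq C\|f\|_{\HT^{\infty}(\Pi_{\w})}\|x\|_{D_{A}(\theta,1)}.
\]
\end{theorem}
\begin{proof}
Suppose that $|f|\leq1$. For $t\geq1$ let $J_{t}:=t(t+\w+A)^{-1}$, so that $\|J_{t}\|\leq K$. We first prove that
\begin{equation}\label{eq:scale}
\|f(A)J_{t}^{2}\|\leq6K(t/\w)^{\theta}.
\end{equation}
Let $\psi:\R\to[0,1]$ be the continuous function which is $0$ on $(-\infty,-\w/2]$, is $1$ on $[-\w/4,\infty)$ and is affine in between. Put $g(z):=f(z)t^{2}(t+\w+z)^{-2}$ and $F(z):=\psi(\Real z)g(z)$, extended by zero to $\C$. Then $\db F(z)=\frac12\psi'(\Real z)g(z)$ and $|g(\xi+iy)|\leq t^{2}/(t^{2}+y^{2})$. Hence
\[
\frac1\pi\int_{\{\Real z<0\}}\frac{|\db F(z)|}{|\Real z|}\,\ud m(z)\leq\frac{2t}{\w}.
\]
For $\rho>0$ let $F_{\rho}:=\Ca(\chi_{0,\rho}\,\db F)\in\A_{0}(\overline{\C_{+}})$. By \eqref{eq:Green} one has $F_{\rho}=\chi_{0,\rho}F-\Ca(F\,\db\chi_{0,\rho})$, so $\|F_{\rho}\|_{\infty}\leq3$ by \eqref{eq:bump}. Theorem \ref{thm:localization} gives $\|F_{\rho}(A)\|\leq6K(t/\w)^{\theta}$. By \eqref{eq:calculus}, dominated convergence and \eqref{eq:line}, $F_{\rho}(A)\to g(A)=f(A)J_{t}^{2}$ as $\rho\to\infty$. This proves \eqref{eq:scale}.

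If $x=x_{0}+x_{1}$ with $x_{1}\in D(A)$, then
\[
\|x-J_{t}x\|\leq(1+K)\|x_{0}\|+Kt^{-1}\|(\w+A)x_{1}\|.
\]
By the definition of the real interpolation norm, it follows that
\begin{equation}\label{eq:interpolation}
\|x\|+\sum_{k=0}^{\infty}2^{k\theta}\|x-J_{2^{k}}x\|\leq C'\|x\|_{D_{A}(\theta,1)}.
\end{equation}
In particular $J_{2^{k}}^{2}x\to x$. From $J_{t}=\frac12J_{2t}(1+J_{t})$ one obtains $J_{2t}^{2}-J_{t}^{2}=\frac14J_{2t}^{2}(3+J_{t})(1-J_{t})$, and therefore
\[
x=J_{1}^{2}x+\frac14\sum_{k=0}^{\infty}J_{2^{k+1}}^{2}(3+J_{2^{k}})(x-J_{2^{k}}x).
\]
Apply the closed operator $f(A)$ term by term, and use \eqref{eq:scale} and \eqref{eq:interpolation}.
\end{proof}

\subsection{Rational approximation}

A one-step method for the equation $u'=-Au$, with rational stability function $r$, is called \emph{A-stable} if $|r(z)|\leq1$ whenever $\Real z\leq0$. Under \eqref{eq:half-plane}, the classical stability bounds for such methods are linear in the number of steps or in the dimension; see \cite{Lubich-Nevanlinna}. We obtain sublinear bounds, for arbitrary step sizes.

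\begin{corollary}
Let $r$ be the stability function of an A-stable method, of degree $\ell\geq1$. Let $N:=\dim X\in\N\cup\{\infty\}$. Then
\[
\Big\|\prod_{j=1}^{n}r(-h_{j}A)\Big\|\leq60K\min(\ell n,N)^{\theta}
\]
for all $n\in\N$ and $h_{1},\ldots,h_{n}>0$. If $N<\infty$, then also $\|e^{-tA}\|\leq60KN^{\theta}$ for all $t\geq0$.
\end{corollary}
\begin{proof}
The function $\prod_{j}r(-h_{j}z)$ has degree at most $\ell n$. Both this function and $e^{-tz}$ are bounded by $1$ on $\overline{\C_{+}}$. Now use Theorem \ref{thm:rational} and Corollary \ref{cor:algebraic}.
\end{proof}

\section{Sharpness}\label{sec:sharpness}

\subsection{Dependence on the Kreiss constant}

The following example is a variant of the weighted shifts of Bonilla and M\"uller \cite{Bonilla-Muller}, adjusted so as to track the Kreiss constant.

\begin{proposition}\label{prop:sharp}
For each $K>9$ and each even $N\in\N$ there is an $N\times N$ matrix $T$ which satisfies \eqref{eq:Kreiss} in the Euclidean operator norm and for which
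\[
\|T^{N-1}\|=\frac9K\Big(\frac N2\Big)^{1-81K^{-2}}.
\]
\end{proposition}
\begin{proof}
Write $N=2L$, $\eps:=81K^{-2}$, $\alpha:=(1-\eps)/2$ and $j':=N+1-j$. Let
\[
w_{j}:=(j/L)^{\alpha}\quad(1\leq j\leq L),\qquad w_{j}:=\sqrt{\eps}\,(L/j')^{\alpha}\quad(L<j\leq N).
\]
Define $T$ on the standard basis by $Te_{j}:=(w_{j+1}/w_{j})e_{j+1}$ for $j<N$, and $Te_{N}:=0$. Then $\|T^{N-1}\|=w_{N}/w_{1}=\sqrt{\eps}\,L^{1-\eps}$, which is the stated value.

The matrix $S_{n}:=\sum_{k=0}^{n-1}T^{k}$ has entry $w_{i}/w_{j}$ at $(i,j)$ if $0\leq i-j<n$, and its other entries vanish. We estimate its three nonzero $L\times L$ blocks, using that $\sum_{j=1}^{n}j^{-2\alpha}\leq n^{\eps}/\eps$.

In the block $i,j\leq L$ the nonzero entries are $(i/j)^{\alpha}$. Those with $j\geq n$ are at most $2$ and lie on $n$ diagonals, so they form a matrix of norm at most $2n$. The others have $j<n$ and $i<2n$, and the sum of their squares is at most $2n(2n)^{1-\eps}n^{\eps}/\eps\leq4n^{2}/\eps$. So this block has norm at most $4n/\sqrt{\eps}$. The block $i,j>L$ arises from it by transposing and reversing the indices, and has the same norm.

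In the block $j\leq L<i$ the nonzero entries are $\sqrt{\eps}\,(L/i')^{\alpha}(L/j)^{\alpha}$, and they occur only for $i',j>L-n$. The sequence $(L/j)^{2\alpha}$ decreases, so the Hilbert--Schmidt norm of this block is at most
\[
\sqrt{\eps}\sum_{\max(L-n,0)<j\leq L}\Big(\frac Lj\Big)^{2\alpha}\leq\sqrt{\eps}\,\frac nL\sum_{j=1}^{L}\Big(\frac Lj\Big)^{2\alpha}\leq\frac{n}{\sqrt{\eps}}.
\]
Altogether $\|S_{n}\|\leq9n/\sqrt{\eps}=Kn$. Since $T$ has nonnegative entries, for $|z|=\rho>1$ we conclude that
\[
\|R(z,T)\|\leq\|R(\rho,T)\|=\Big\|\sum_{n=1}^{\infty}(\rho^{-n}-\rho^{-n-1})S_{n}\Big\|\leq\frac{K}{\rho-1}.\qedhere
\]
\end{proof}

\subsection{Dependence on the space}

Finally we show that the geometric assumption is necessary. The proof combines diagonal operators, as used in \cite{McCarthy-Schwartz,STW,Nikolski}, with highly conditional bases of the kind constructed in \cite{AAW}.

\begin{proposition}\label{prop:converse}
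Let $X$ be a Banach space which is not superreflexive. Then there exist $K\geq1$ and $c>0$ with the following property. For each even $N\in\N$ there is an operator $T$ on an $N$-dimensional subspace of $X$ which satisfies \eqref{eq:Kreiss} and $\|T^{N}\|\geq cN$.
\end{proposition}
\begin{proof}
Some nonreflexive space $Y$ is finitely representable in $X$, and it suffices to find the subspaces in $Y$. By the theorem of Singer and Pe{\l}czy\'nski \cite{Singer,Pelczynski}, there are a bounded basic sequence $(x_{k})_{k\in\N}$ in $Y$ and an $x^{*}\in Y^{*}$ with $x^{*}(x_{k})=1$ for all $k$. Let $P_{k}$ be the associated partial sum projections, and put $P_{0}:=0$ and $x_{0}:=0$. Write $N=2L$. The vectors
\[
y_{2k-1}:=x_{k}-x_{k-1}-x_{L+k},\qquad y_{2k}:=x_{k}-x_{k-1}+x_{L+k}\qquad(1\leq k\leq L)
\]
form a basis of the span $Y_{N}$ of $x_{1},\ldots,x_{N}$. Its partial sum projections $Q_{j}$ satisfy, for $y\in Y_{N}$,
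\begin{align*}
Q_{2k}y&=P_{k}y+x^{*}(P_{L}y-P_{k}y)x_{k}+(P_{L+k}-P_{L})y,\\
(Q_{2k}-Q_{2k-1})y&=\tfrac12x^{*}\big((P_{L}-P_{k-1}+P_{L+k}-P_{L+k-1})y\big)y_{2k}.
\end{align*}
So $\|Q_{j}\|\leq\beta$ for a constant $\beta$ independent of $j$ and $N$.

Define $T\in\La(Y_{N})$ by $Ty_{j}:=e^{i\pi j/N}y_{j}$. Summation by parts gives, for $|z|>1$,
\[
\|R(z,T)\|\leq\beta\Big(\frac{1}{|z|-1}+\int_{0}^{2\pi}\frac{\ud s}{|z-e^{is}|^{2}}\Big)\leq\frac{(1+\pi)\beta}{|z|-1}.
\]
The vector $y:=\sum_{j=1}^{N}y_{j}=2x_{L}$ is bounded independently of $N$. On the other hand, $T^{N}y=\sum_{j=1}^{N}(-1)^{j}y_{j}=2\sum_{k=1}^{L}x_{L+k}$, so that $x^{*}(T^{N}y)=N$.
\end{proof}

\begin{remark}\label{rem:type}
By Theorem \ref{thm:main} and Proposition \ref{prop:converse}, a Banach space is superreflexive if and only if, for each fixed $K$, the Kreiss matrix theorem holds on its $N$-dimensional subspaces with a bound $o(N)$. There are nonreflexive spaces of type $2$ \cite{James78}, and these have finite cotype. Hence, in contrast with the situation for $C_{0}$-groups in \cite{Rozendaal}, nontrivial type and finite cotype do not suffice for Theorem \ref{thm:main}.
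\end{remark}

\end{document}
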